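\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\kV}{\mathcal{V}}
\newcommand{\sz}[1]{\langle #1\rangle}
\newcommand{\bnd}{\mathbf{bnd}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Card}{Card}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title[Poisson boundary of metabelian affine groups]{The Poisson boundary of metabelian affine groups over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Poisson boundary of every finitely supported random walk by affine maps with commuting linear parts, over an arbitrary field. This includes triangular matrices of size two with arbitrary complex entries, and all finitely generated torsion-free metabelian groups, among them Baumslag's groups. For centered walks the boundary, when it is not trivial, is built from completions of the module of translations, each taken along the range of a random walk on $\Z^r$.
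\end{abstract}

\maketitle

\noindent\textbf{A.M.S. classification:} 60J50; 60B15; 20F16; 11B30; 11R06.

\section{Introduction}

The Poisson boundary of a random walk on a group records what can be known about the remote future of a sample path, and it represents the bounded harmonic functions. For matrices with algebraic entries it is assembled from the places of the field. This was shown by Brofferio \cite{Bro} for rational affinities, by Schapira \cite{Sch} for triangular matrices over a number field, and by Brofferio and Schapira \cite{BS} for $GL_d(\Q)$. In the triangular case a place contributes only if it sees a contraction on average, so centered walks have a trivial boundary.

With transcendental entries this picture fails already in size two. The lamplighter groups over $\Z^d$ are groups of affinities, and for $d\ge3$ their simple random walks have a non-trivial boundary \cite{KV}. It is the space of limit configurations, by work of Erschler \cite{Ers}, Lyons and Peres \cite{LP}, and Frisch and Silva \cite{FS}. Configurations make sense there because the multipliers are linearly independent monomials. In general the multipliers satisfy relations. The standard example is Baumslag's group $B_d(\Z)$, generated by
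$$y\mapsto y+1,\qquad y\mapsto t_iy,\qquad y\mapsto(1+t_i)y\qquad(1\le i\le d),$$
with $t_1,\dots,t_d$ algebraically independent. Erschler and Frisch \cite{EF} reduced the triviality of the boundary of triangular groups to size two and decided it in positive characteristic. Erschler, Frisch and Rychnovsky \cite{EFR}, who trace the question in size two back to Furstenberg \cite[p.~215]{F2}, proved that the boundary of $B_2(\Z)$ is not trivial. As far as we know, the boundary of the simple random walk had not been identified on any $B_d(\Z)$ with $d\ge2$.

We identify the boundary for all finitely supported walks by affine maps whose linear parts commute. With a drift, absolute values still give the answer, as in \cite{Bro,Sch}. Our main concern is the centered case. There the translation part converges in a completion which depends on the path itself, and we show that this completion and the limit form the whole boundary. Measures of infinite support and groups with a non-abelian commutator subgroup are not treated.

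The main tools are two inequalities for finite subsets of the module, which replace the linear independence of monomials. The first rests on the submodularity of entropy and on the Mahler measure, whose link with entropy goes back to \cite{LSW}. The second is proved by extremizing a ratio, in the manner of Petridis \cite{Pet}. We also use coarse trajectories, as in \cite{FS}, and an exchange of increments close to the cube independence of \cite{EFR}. Maximality comes from Kaimanovich's entropy criterion \cite{Kai}.

\section{Statement of results}\label{secresult}

Let $\K$ be a field and $\mu$ a finitely supported probability measure on the invertible affine maps $g:y\mapsto T_gy+y_g$ of $\K^d$. We assume that the $T_g$, $g\in\supp\mu$, commute, and we call $\Gamma$ the group generated by $\supp\mu$. A path is an element $\omega=(g_n)_{n\ge1}$ of the compact space $\Omega$ of sequences in $\supp\mu$. We write $\pp$ for the product measure and $\vartheta$ for the shift. The walk $x_n=g_1\cdots g_n$ has linear part $T_n$ and translation part $y_n$.

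Let $\bnd$ be the map from $\Omega$ to the Poisson boundary. A map $Z$ from $\Omega$ to a $\Gamma$-set \emph{realizes the Poisson boundary} if $Z(\omega)=g_1Z(\vartheta\omega)$ almost surely, and $Z$ and $\bnd$ have the same fibres on a set of full measure. The target of $Z$, with the law of $Z$, is then the Poisson boundary.

Suppose first that $\mu$ is \emph{primary}: each $T_g$ has a single eigenvalue, and it lies in $\K$. This is automatic for $d=1$. We may take $\K$ finitely generated. Write the group of eigenvalues as $F\times\chi(\Z^r)$, with $F$ finite and $\chi:\Z^r\to\K^*$ an injective homomorphism. This defines a homomorphism $s:\Gamma\to\Z^r$, and we put $S_n=s(x_n)$ and $\phi=\E[S_1]$. Let $\tau$ be the transcendence degree of the field generated by $\chi(\Z^r)$, and
$$\kappa=\tau\ \text{ in positive characteristic},\qquad \kappa=\min(r,\tau+1)\ \text{ in characteristic }0.$$

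The matrices $u_\gamma=\chi(-s(\gamma))T_\gamma$, $\gamma\in\Gamma$, form a finitely generated abelian group, and their eigenvalues are roots of unity. Hence the additive group $\Lambda$ generated by the $u_\gamma y_g$, $g\in\supp\mu$, is finitely generated, and the $u_\gamma$ act on it with polynomial growth. Fix a finite generating set $\Sigma=-\Sigma\ni0$ of $\Lambda$. For some $b_0\ge1$,
\begin{equation}\label{incr}
y_{k+1}-y_k\ \text{ is a sum of at most $(k+2)^{b_0}$ elements of }\chi(S_k)\Sigma .
\end{equation}
The group $\Gamma$ preserves $M=\sum_{s}\chi(s)\Lambda$.

Let $|\cdot|$ be the sup norm on $\Z^r$, let $a=2b_0+3$, and let $0<\theta<1$. For non-empty $X\subset\Z^r$ and $y\in M$ we set
$$w_X(s)=(1+|s|)^{-a}\exp\frac{\dist(s,X)}{(1+|s|)^\theta},$$
$$\|y\|_X=\inf\Big\{\sum_iw_X(s_i)\ \Big|\ y=\sum_i\chi(s_i)\sigma_i,\ \sigma_i\in\Sigma\Big\}.$$
Let $\widehat M_X$ be the Hausdorff completion of $M$ for this seminorm. Concretely, it is the group of $w_X$-summable configurations $\Z^r\to\Lambda$, modulo the closure of the finitely supported relations. The group $\Gamma$ acts on it by affine homeomorphisms.

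Write $X\sim X'$ if, for some $C$, every point $s$ of either set is within $C(1+|s|)^\theta$ of the other. Then $w_X/w_{X'}$ is bounded above and below, so $\widehat M_X$ depends only on the class $[X]$. We put
$$\mathbf B=\coprod_{[X]}\widehat M_X .$$

Finally, let $(|\cdot|_v)_{v\in\kV}$ be the measured family of absolute values of $\K$ recalled in Section \ref{secprel}, extended to $\K^d$ by the maximum. Let $l_v$ be the linear form on $\R^r$ with $l_v(s)=\ln|\chi(s)|_v$ on $\Z^r$, and $\phi_v=l_v(\phi)$. We call $\mathbf B^-$ the completion of $\K^d$ for the distance $\int_{\{\phi_v<0\}}\min(1,|y-y'|_v)\,|\phi_v|\,dv$.

\begin{theo}\label{main}
Let $\mu$ be primary.
\begin{itemize}
\item[(a)] If $\phi\ne0$, then $y_n$ converges almost surely in $\mathbf B^-$, and the limit realizes the Poisson boundary.
\item[(b)] If $\phi=0$, and $\kappa\le2$ or $\Gamma$ is abelian, the Poisson boundary is trivial.
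\item[(c)] Suppose that $\phi=0$, that $\kappa\ge3$ and that $\Gamma$ is not abelian. Let $1-\delta<\theta<1$, where $\delta=1/(6400r^2)$, and let $X=X(\omega)=\{S_k\mid k\ge0\}$. Then almost surely $y_n$ converges in $\widehat M_X$, and
$$Z(\omega)=\big([X],\ \lim y_n\big)\in\mathbf B$$
realizes the Poisson boundary, which is not trivial.
\end{itemize}
\end{theo}

For $B_d(\Z)$ we have $r=2d$ and $\kappa=d+1$, so the simple random walk falls under (c) as soon as $d\ge2$.

In general, after a finite extension of $\K$, the space $\K^d$ is the sum of the common generalized eigenspaces of the $T_g$, and $\mu$ induces a primary measure on each of them.

\begin{cor}\label{cor}
The Poisson boundary of $\mu$ is the product of the boundaries of its primary components, equipped with the joint law of the limits. This applies to every finitely supported measure on a metabelian group with torsion-free commutator subgroup.
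\end{cor}

Part (c) is the heart of the theorem. The convergence in it follows from \eqref{incr} and from $|S_k|=k^{1/2+o(1)}$, and the relation $Z(\omega)=g_1Z(\vartheta\omega)$ is clear. The rest is divided into three propositions, all under the hypotheses of (c).

\begin{prop}\label{prop1}
There are compact sets $\kK_1\subset\kK_2\subset\cdots$ in $\Omega$, with $\pp(\kK_j)\to1$, such that the relation $Z(\omega)=Z(\omega')$ is closed in each $\kK_j\times\kK_j$.
\end{prop}

\begin{prop}\label{prop2}
Let $N_j(n)$ be the largest number of values taken by $x_n$ on a fibre of $Z|_{\kK_j}$. Then $\liminf_n\frac1n\ln N_j(n)=0$.
\end{prop}

\begin{prop}\label{prop3}
The map $Z$ is not almost surely constant.
\end{prop}

They are combined through the following form of Kaimanovich's criterion.

\begin{theo}[cf.\ {\cite[Theorem 4.6]{Kai}}]\label{crit}
Let $Z$ be a map from $\Omega$ to a $\Gamma$-set with $Z(\omega)=g_1Z(\vartheta\omega)$ almost surely. Suppose that, on a set of full measure, $Z$ has the same fibres as a Borel map $\beta$ to a standard Borel space, and that $\liminf H(x_n|\beta)/n=0$. Then $Z$ realizes the Poisson boundary.
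\end{theo}

Indeed, let $\beta(\omega)$ be the sequence of compact sets $Z^{-1}(Z(\omega))\cap\kK_j$. On $\bigcup_j\kK_j$ it has the same fibres as $Z$. It is Borel because, by Proposition \ref{prop1}, the $\omega\in\kK_i$ whose fibre meets a given closed subset of $\kK_j$ form a closed set. Moreover
\begin{equation}\label{count}
H(x_n|\beta)\le\ln2+\ln N_j(n)+n\,(1-\pp(\kK_j))\ln\Card\supp\mu .
\end{equation}
So the three propositions imply (c).

Section \ref{secprel} collects the background. Section \ref{secineq} contains the two inequalities, and Section \ref{secpath} applies them to the walk. The propositions are proved in Sections \ref{secp1} and \ref{secp2}. Section \ref{secrest} treats (a), (b) and the corollary. The proof of the first inequality is deferred to the appendix.

\section{Preliminaries}\label{secprel}

The letters $c$ and $C$ denote positive constants which may change from line to line.

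\medskip\noindent\textbf{Entropy:} We write $H$ for entropy and $I$ for mutual information. For independent variables in an abelian group, entropy is submodular \cite{KV}:
\begin{equation}\label{submod}
H(Y+Y'+N)-H(Y+Y')\le H(Y+N)-H(Y).
\end{equation}

Since we do not ask $\supp\mu$ to generate $\Gamma$ as a semigroup, we recall the proof of Theorem \ref{crit}. For each $n$, the variable $\beta$ is a function of $(x_n,\beta\circ\vartheta^n)$. So it is tail measurable, hence a function of $\bnd$ (see \cite{Der,KV}). The pairs $(g_1,\beta)$ and $(g_1,\beta\circ\vartheta)$ determine each other, so the chain rule gives
$$I(x_n;\beta)=I(g_1,\dots,g_n;\beta)=nI(g_1;\beta).$$
The same holds for $\bnd$. Thus $I(g_1;\bnd)\le\lim H(x_n)/n=I(g_1;\beta)$, and $I(g_1,\dots,g_n;\bnd\,|\,\beta)=0$ for all $n$. Hence $\bnd$ is a function of $\beta$.

\medskip\noindent\textbf{Absolute values:} A finitely generated field $\K$ carries absolute values $|\cdot|_v$, indexed by a measure space $(\kV,dv)$, with the following properties.
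\begin{itemize}
\item The archimedean $v$ have finite total measure.
\item For $y\in\K^*$, the function $\ln|y|_v$ is integrable and has integral $0$.
\item Only finitely many $y$ have height $\mathrm{ht}(y)=\int\ln^+|y|_v\,dv$ below a given bound.
\end{itemize}
In characteristic $0$ this is due to Moriwaki \cite{Mor}; see also \cite[\S3.2.6 and \S3.5]{CM}. In positive characteristic one takes the prime divisors of a normal projective model, weighted by their degrees. The seminorm $\int|l_v(s)|\,dv$ equals $2\,\mathrm{ht}(\chi(s))$ on $\Z^r$, so by the last property it is a norm on $\R^r$.

\medskip\noindent\textbf{Bodies and boxes:} Let $A=\Z[\chi(\Z^r)]\subset\K$, so that $M$ is a finitely generated torsion-free $A$-module. A \emph{body} is a finite symmetric subset $U$ of $M$ (or of $A$) containing $0$. We set $\sz U=\ln\Card U$. Throughout, $qU$ denotes the set of \emph{sums} of at most $q$ elements of $U$. For bodies $U$ and $W$,
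\begin{equation}\label{crude}
\sz{qU}\le\Card U\cdot\ln(q+1),
\end{equation}
\begin{equation}\label{ruzsa}
\sz U+\sz W\le\sz{U+W}+\sz{2U\cap2W}\le\sz{3U}+\sz{3W}.
\end{equation}
The first inequality in \eqref{ruzsa} comes from the fibres of $U\times W\to U+W$. The second is Ruzsa's triangle inequality $\sz{U+W}+\sz J\le\sz{U+J}+\sz{W+J}$ for $J=2U\cap2W$. We put
$$D_\rho=\{0\}\cup\{\pm\chi(t)\mid|t|\le\rho\},\qquad B(s,\rho)=\bigcup_{|t-s|\le\rho}\chi(t)\Sigma,$$
and $D_\rho U$ is the set of products. We speak of the \emph{free case} when the characteristic is $0$ and $r=\tau$. Then $A$ is a ring of Laurent polynomials over $\Z$, and $\kappa=r$.

\begin{lem}\label{box}
Let $\rho\ge1$ and $q\ge2$.
\begin{itemize}
\item[(i)] $\sz{qB(0,\rho)}\le C\rho^\kappa\ln q$. Outside the free case, $\sz{qB(0,\rho)}\le C\rho^\kappa$ if $\ln q\le\rho$. The same bounds hold for $qD_\rho$.
\item[(ii)] $qB(0,\rho)\cap qB(s,\rho)=\{0\}$ if $|s|\ge C(\rho+\ln q)$.
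\end{itemize}
\end{lem}

\begin{proof}
(i) In the free case use \eqref{crude}. Otherwise, choose a transcendence basis of the fraction field of $A$, and let $A_0$ be the polynomial ring it generates over the prime ring. Then $M$ lies in a finite dimensional space over the fraction field of $A_0$. In a basis, the elements of $\Sigma$ and the matrices of the generators of $\chi(\Z^r)$ and their inverses have a common denominator. After multiplication by its $\lceil C\rho\rceil$-th power, an element of $qB(0,\rho)$ has coordinates in $A_0$ of degree at most $C\rho$. In characteristic $0$ their coefficients are at most $qe^{C\rho}$. Counting such polynomials gives both bounds.

(ii) Let $y$ be a non-zero coordinate in $\K^d$ of a common element. Both $y$ and $\chi(-s)y$ have height at most $C(\rho+\ln q)$, and $\mathrm{ht}(1/y)=\mathrm{ht}(y)$. Hence $c|s|\le\mathrm{ht}(\chi(s))\le C(\rho+\ln q)$.
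\end{proof}

\noindent\textbf{The walk $S_n$:} From here to the end of Section \ref{secp2} we are in case (c). So $S_n$ is a centered walk which generates $\Z^r$, with $r\ge3$ and steps bounded by some $R_0$. We use the classical facts that $|S_k|=k^{1/2+o(1)}$ almost surely and that $\pp(S_n=s)\le Cn^{-r/2}e^{-c|s|^2/n}$. The latter implies, for a coordinate subgroup $\Delta\cong\Z^\kappa$ of $\Z^r$ and any function $p\ge0$,
\begin{equation}\label{coset}
\E[p(-S_n)]\le Cn^{-\kappa/2}\sup_s\sum_{t\in s+\Delta}p(t).
\end{equation}

\section{Two inequalities for bodies}\label{secineq}

When a subspace is added to a space of Laurent polynomials, the number of new leading exponents is at most its dimension. The next lemma, proved in the appendix, provides a substitute for this fact in $M$.

\begin{lem}\label{profile}
There are a coordinate subgroup $\Delta\cong\Z^\kappa$ and a constant $C_0$ with the following property. Let $C_0\le\rho\le q\le e^\rho$. Let $U_0,\dots,U_J$ be bodies, put $U_j^*=q^{C_0}(D_{C_0\rho}U_j)$, and let $q_j$ be positive integers with $\sz{q_jU_j^*}\le2^{-j}q_j$. Then there are functions $p_j:\Z^r\to[0,\infty)$ such that, for every $s$,
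\begin{itemize}
\item[(i)] $\sum_{t\in s+\Delta}p_j(t)\le C_0\sz{q_jU_j^*}$;
\item[(ii)] $\sum_jp_j(s)\ge1$ if $(U_0+\dots+U_J)\cap qB(s,\rho)\ne\{0\}$.
\end{itemize}
The function $p_j$ does not depend on $U_0,\dots,U_{j-1}$, and it is translated by $t$ when $U_j,\dots,U_J$ are all multiplied by $\chi(t)$.
\end{lem}

This controls the intersection of a body with a small box. The second inequality controls the intersection of two bodies which are both spread out.

\begin{lem}\label{kneser}
Let $0<\eta\le1$ and $b\ge1$. There is $C$ such that, for all large $L$, all bodies $P\subset L^bB(0,L)$ and all bodies $Y$,
$$\sum_{t\in\Z^r}e^{-|t|/L}\,\sz{\chi(t)P\cap Y}\le CL^{r-\kappa+\eta}\,\sz{L^CP}\,\sz{L^CY}.$$
\end{lem}

\begin{proof}
Choose a power of two $m$ with $m^\eta\ge2^{r+1}$. Write $m^r=2^p$ and $\xi=1/(6m^r)$. Let $k^*=\lfloor C_*\ln L\rfloor$, where $C_*$ will be fixed in the third step, and put
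$$\Pi=\sz{2^{k^*}P},\qquad q=2^{k^*}L^b,\qquad Q=\lceil L^{2r+1}q^{C_0}\rceil.$$
For a body $U$ let $U^{(i)}$ be the sum of the $\chi(t)U$ over $t\in\{0,\dots,m^i-1\}^r$. For $k\le k^*$ and $m^i\le L$, set
$$F_k(U)=\sum_te^{-|t|/L}\sz{\chi(t)2^kP\cap U},\quad G_{k,i}(U)=\sz{3^{k^*-k}QU^{(i)}},\quad \Phi_{k,i}=\sup_{U\ne\{0\}}\frac{F_k(U)}{G_{k,i}(U)}.$$
Note that $\Phi_{k,i}$ increases with $k$. It suffices to show that $\Phi_{0,0}\le CL^{r-\kappa+\eta}\Pi$.

\smallskip\noindent\textit{First step: with $C'$ independent of $C_*$, for large $L$,}
\begin{equation}\label{apriori}
\Phi_{k,i}\le C'(L/m^i)^rL^{r-\kappa}\,\Pi .
\end{equation}
Call $t$ active if $U\cap qB(t,L)\ne\{0\}$. Only active points contribute to $F_k(U)$, each at most $e^{-|t|/L}\Pi$. In a cube of side $L$, choose a non-zero witness for each active $t$. With their opposites and $0$ they form a body $U_0\subset U$ with at most $CL^r$ elements. By \eqref{crude}, Lemma \ref{profile} applies with $J=0$, $\rho=L$ and $q_0=\lfloor L^{2r+1}\rfloor$. So the cube contains at most $CL^{r-\kappa}\sz{Q(D_{C_0L}U)}$ active points. The set $D_{C_0L}U$ lies in a sum of $C(L/m^i)^r$ bodies $\chi(t)U^{(i)}$. Summing over the cubes gives \eqref{apriori}.

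\smallskip\noindent\textit{Second step: if $m^{i+1}\le\xi L$, $k+2p\le k^*$ and $\Phi_{k+p,i}\le(1+\xi)\Phi_{k,i}$, then $\Phi_{k+2p,i+1}\ge2^{-r-1}\Phi_{k,i}$.}

Let $W,W'$ be bodies and $W''=2W\cap2W'$. The two halves of \eqref{ruzsa} give, for $j<k^*$,
\begin{align*}
F_{j+1}(W+W')+F_{j+1}(W'')&\ge F_j(W)+F_j(W'),\\
G_{j+1,i}(W+W')+G_{j+1,i}(W'')&\le G_{j,i}(W)+G_{j,i}(W').
\end{align*}
Put $\Phi=\Phi_{k+p,i}$ and $\Psi_j=F_{k+j}-\Phi\,G_{k+j,i}$. For $0\le j\le p$ we have $\Psi_j\le0$ on all bodies. Hence
\begin{equation}\label{super}
\Psi_{j+1}(W+W')\ge\Psi_j(W)+\Psi_j(W')\qquad(0\le j<p).
\end{equation}
Choose $U\ne\{0\}$ with $F_k(U)\ge(1-2\xi)\Phi\,G_{k,i}(U)$. For $|t|\le\xi L$ we have $F_k(\chi(t)U)\ge(1-\xi)F_k(U)$, and so
$$\Psi_0(\chi(t)U)\ge-3\xi\Phi\,G_{k,i}(U)\ge-6\xi F_k(U).$$
Let $\widetilde U$ be the sum of the $2^p$ bodies $\chi(m^it)U$, $t\in\{0,\dots,m-1\}^r$. Applying \eqref{super} along a binary tree gives $\Psi_p(\widetilde U)\ge-F_k(U)\ge-F_{k+p}(\widetilde U)$. That is,
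$$2F_{k+p}(\widetilde U)\ge\Phi\,G_{k+p,i}(\widetilde U).$$
Now $\widetilde U^{(i)}=U^{(i+1)}$, so $\widetilde U^{(i+1)}$ lies in a sum of $2^r$ bodies $\chi(t)m^r\widetilde U^{(i)}$. As $m^r\le3^p$, we get $G_{k+2p,i+1}(\widetilde U)\le2^rG_{k+p,i}(\widetilde U)$. The claim follows.

\smallskip\noindent\textit{Third step.} We may assume $\Phi_{0,0}\ge\Pi>0$. Start from $(k,i)=(0,0)$. As long as $m^{i+1}\le\xi L$, move to $(k+p,i)$ if this multiplies $\Phi_{k,i}$ by more than $1+\xi$, and to $(k+2p,i+1)$ otherwise. There are at most $\ln L/\ln m$ moves of the second kind, and together they divide $\Phi_{k,i}$ by at most $L^\eta$. By \eqref{apriori}, the number $N$ of moves of the first kind satisfies $(1+\xi)^N\le C'L^{2r+1}$. So $C_*$ can be chosen such that $k+2p\le k^*$ throughout. At the end $m^i>\xi L/m$, and \eqref{apriori} gives $\Phi_{0,0}\le L^\eta\Phi_{k,i}\le CL^{r-\kappa+\eta}\Pi$.
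\end{proof}

\section{Estimates along the path}\label{secpath}

For $0<\alpha<1/2$ and $b\ge1$, consider the following set of finite sums, carried by a thick tube around the far part of the path:
$$V_n=V_n^{\alpha,b}=\sum_{k\ge n,\ k\text{ even}}k^bB(S_k,k^\alpha).$$

\begin{lem}\label{far}
$\pp\big(V_n\cap n^bB(0,n^\alpha)\ne\{0\}\big)\le Cn^{\alpha-1/2}\ln n$ for $n\ge2$.
\end{lem}

\begin{proof}
Let $n$ be large and $m_j=2^jn$. Let $U_j$ be the part of the sum with $m_j\le k<2m_j$. We apply Lemma \ref{profile} with $\rho=n^\alpha$, $q=n^b$ and $q_j=m_j^{r+3}$. The body $q_jU_j^*$ lies in the sum of the $m_j^CB(S_k,Cm_j^\alpha)$ over these $k$, so the hypothesis follows from \eqref{crude}.

Cut $[m_j,2m_j)$ into intervals of length about $m_j^{2\alpha}$. The boxes belonging to one interval lie in a single box, whose radius has $\kappa$-th moment at most $Cm_j^{\alpha\kappa}$. By Lemma \ref{box}(i),
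$$\E\sz{q_jU_j^*}\le Cm_j^{1+\alpha(\kappa-2)}\ln m_j.$$
The function $t\mapsto p_j(S_{m_j}+t)$ is independent of $S_{m_j}$. Since $\kappa\ge3$, \eqref{coset} gives $\E[p_j(0)]\le Cm_j^{\alpha-1/2}\ln m_j$. Sum over $j\le J$ and let $J\to\infty$.
\end{proof}

From now on $n$ is a large power of $2$, and $\epsilon=1/(32r^2)=200\delta$. We use the following scales, all rounded down to powers of $2$:
$$n_i=n^{1-i\delta}\ \ (1\le i\le5),\qquad\ell=n^{1-7\delta},\qquad\lambda=n^{1/2-3\delta},\qquad\rho=n^\epsilon.$$
By Hoeffding's inequality, outside an event of probability $O(1/n)$,
\begin{equation}\label{diam}
|S_j-S_k|\le\lambda/2\qquad\text{for all }j,k\le n\text{ with }|j-k|\le\ell .
\end{equation}
The \emph{skeleton} of a path is the sequence of the $S_k$ with $k\le n$ a multiple of $\rho$. There are at most $\exp(Cn^{1-\epsilon}\ln n)$ skeletons. For multiples $j<k\le n$ of $\rho$, the skeleton determines the thin tube
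$$W[j,k)=W^b[j,k)=n^b\bigcup_{j\le i<k,\ \rho\mid i}B(S_i,R_0\rho).$$
It contains $y_k-y_j$ if $b\ge b_0+2$. By \eqref{crude}, for any fixed $C$ and large $n$,
\begin{equation}\label{thin}
\sz{n^CW[j,k)}\le(k-j)\,n^{r\epsilon}.
\end{equation}

The next lemma says that the path can produce only few elements of a box which it does not approach.

\begin{lem}\label{few}
Fix $1/2-\delta/3<\alpha<1/2$ and $b\ge1$, and put $U=W[n_3,n)+V_{n_2}$. There are $C_1$ and $c$ such that the following holds with probability at least $1-n^{-c}$. Let $E=\{0\}$, or $E=n^bB(s,\lambda)$ with $|s|\le n_3^\alpha/2$ and $\dist(s,X)\ge C_1\lambda$. Then
$$\sz{W[0,n_3)\cap(E+U)}\le n^{1-\epsilon}\qquad\text{and}\qquad\sz{E\cap(W[0,n)+V_{n_2})}\le n^{1-\epsilon}.$$
\end{lem}

\begin{proof}
Let $C_2$ be the constant of Lemma \ref{kneser} for $\eta=1/50$, $L=\lambda$ and bodies in $2n^bB(0,\lambda)$. Put $q=n^{b+C_2+4}$. Let $\mathcal A$ be the event that \eqref{diam} holds, that $|S_k|\le n_2^\alpha/4$ for $k\le n_3$, and that
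$$qV_{n_2}\cap qB(0,n_2^\alpha)=\{0\},\qquad 2U\cap2n^bB(0,n_3^\alpha)=\{0\}.$$
Hoeffding's inequality and Lemma \ref{far}, used at times $n_2$ and $n_3$ with a larger $b$, give $\pp(\mathcal A)\ge1-n^{-c}$. On $\mathcal A$ we have $2E\cap2U=\{0\}$. So an element $z+u$ of $E$, with $z\in W[0,n_3)$ and $u\in U$, is determined by $z$, and the second bound follows from the first.

Let $\ell'=n^{1-1/(4r)}$, rounded as before. For multiples $k$ of $\ell$ with $0<k\le n_3$, put $W_k=W[k-\ell,k-\ell')$ and $W_k'=W[k-\ell',k)$. We count the families $z_k\in W_k$, $z'_k\in W'_k$ with $\sum(z_k+z_k')\in E+U$. Once all the $z'_j$ and the $z_j$ with $j<k$ are chosen, two possible values of $z_k$ differ by an element of
$$J_k=2W_k\cap\big(2E+2nW[k,n)+2V_{n_2}\big).$$
We show that $\sz{J_k}\le n^{4/5}$ for all $k$ and $E$, outside an event of probability $n^{-c}$. By \eqref{thin}, the logarithm of the count is then at most
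$$Cn^{7\delta}\big(n^{4/5}+n^{1-1/(4r)+r\epsilon}\big)\le n^{1-\epsilon}.$$

If $E=\{0\}$, put $E'=\{0\}$. Otherwise choose $s'\in\lambda\Z^r$ within $\lambda$ of $s-S_k$, and put $E'=2n^bB(s',2\lambda)$. On $\mathcal A$ we have $(C_1-1)\lambda\le|s'|\le\sqrt n$, so there are at most $Cn^{(7+3r)\delta}$ pairs $(k,E')$. Fix one, and set
$$P=\chi(-S_{k-\ell'})\,2W_k,\qquad t=S_{k-\ell'}-S_k,$$
$$Y=2n^bB(0,\lambda)\cap\Big(E'+\chi(-S_k)\big(2nW[k,n)+2V_{n_2}\big)\Big).$$
These three objects depend on disjoint sets of increments, so they are independent. On $\mathcal A$, when $E'$ arises from $E$, we have $\chi(-S_k)J_k\subset\chi(t)P\cap Y$. We claim that then also
\begin{equation}\label{good}
P\subset2n^bB(0,\lambda),\quad|t|\le\lambda,\quad\sz{n^{C_2}P}\le n^{1+r\epsilon},\quad\sz{n^{C_2}Y}\le n^{1+r\epsilon}.
\end{equation}

Only the last bound needs an argument. An element of $n^{C_2}Y$ has the form $e+\chi(-S_k)(w+v)$, with $e\in n^{C_2}E'$, $w\in qW[k,n)$ and $v\in2n^{C_2}V_{n_2}$. Two elements with the same $w$ differ by some $e'+\chi(-S_k)v'\in\frac q2B(0,\lambda)$, with $e'\in2n^{C_2}E'$ and $v'\in qV_{n_2}$. Then $v'\in qB(0,n_2^\alpha)$, so $v'=0$. If $C_1$ is large, Lemma \ref{box}(ii) now gives $e'=0$. Thus $w$ determines the element, and \eqref{thin} proves the claim.

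Condition on $P$ and $Y$, bound the law of $t$ by $C\ell'^{-r/2}$, and apply Lemma \ref{kneser}. The expectation of $\sz{\chi(t)P\cap Y}$ on the event \eqref{good} is at most
$$C\ell'^{-r/2}\lambda^{r-\kappa+\eta}n^{2+2r\epsilon}\le Cn^{5/8+2r\epsilon+\eta}\le n^{7/10}.$$
Here we used $\kappa\ge3$ and $\lambda\le\sqrt n$. Markov's inequality and a union bound over $(k,E')$ finish the proof.
\end{proof}

In the other direction, any thin tube which accounts for $y_n$ must produce many elements in each box visited early by the path. This is the only place where we use that $\Gamma$ is not abelian.

\begin{lem}\label{many}
Fix $0<\alpha<1/2$ and $b\ge b_0+2$. With probability at least $1-n^{-c}$, the following holds for every multiple $k\le n_4$ of $\ell$, and for the tube $W=W^b[0,n)$ of every skeleton:
$$y_n\in W+V_{n_1}\quad\Longrightarrow\quad\sz{n^bB(S_k,\lambda)\cap(2W+2V_{n_1})}>n^{1-\epsilon}.$$
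\end{lem}

\begin{proof}
Choose $g,g'\in\supp\mu$ which do not commute. The maps $gg'$ and $g'g$ have the same linear part, so their translation parts differ by some $z\ne0$. Suppose that $j<n$ is even and $\{g_{j+1},g_{j+2}\}=\{g,g'\}$. Exchanging these two increments changes $y_n$ by $\pm T_jz$, which lies in $E_j=n^{b_0+1}B(S_j,R_0)$. It changes no linear part at an even time.

Fix $k$, and let $\nu=n^{\epsilon/4}$, rounded as before. Call a multiple $j\in[k,k+\ell)$ of $\nu$ \emph{good} if $\{g_{j+1},g_{j+2}\}=\{g,g'\}$ and
$$E_j\cap\sum_{i\ge j+\nu,\ i\text{ even}}E_i=\{0\}.$$
The first condition holds independently for different $j$, with a fixed positive probability. The second fails with probability at most $\nu^{-1/5}$, by Lemma \ref{far} for the walk started at time $j$, with $\alpha=1/4$ and a large $b$. By the inequalities of Chebyshev and Markov, outside an event of probability $C\nu^{-1/5}$ there are at least $c\ell/\nu\ge n^{1-\epsilon/2}$ good times.

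Condition on all the unordered pairs $\{g_{2i-1},g_{2i}\}$. They determine the good times, $S_k$ and $V_{n_1}$. Condition also on the order within every pair which is not at a good time. Assume that there are $N\ge n^{1-\epsilon/2}$ good times and that \eqref{diam} holds at even times. The $2^N$ remaining choices are equally likely. They give distinct values of $y_n$, as one sees at the first good time where two choices differ. Any two of these values differ by an element of $n^bB(S_k,\lambda)$.

So if the conclusion fails for $W$, at most $\exp(n^{1-\epsilon})$ of the values lie in $W+V_{n_1}$. Summing over the skeletons, the conditional probability of a failure is at most $2^{-N}\exp(Cn^{1-\epsilon}\ln n)$. Finally there are at most $Cn^{7\delta}$ values of $k$, and $7\delta<\epsilon/20$.
\end{proof}

\section{Proof of Proposition \ref{prop1}}\label{secp1}

Fix exponents
$$\max(\theta/2,\ 1/2-\delta/3)<\alpha_0<\alpha_1<\alpha_2<1/2.$$
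Take $b_1$ large in terms of $b_0$ and $r$, and then $b_2$ large in terms of $b_1$. By the Borel--Cantelli lemma and the theorems of Egorov and Lusin, there is an increasing sequence of compact sets $\kK=\kK_j$, of probability tending to $1$, on each of which:
\begin{itemize}
\item $\ln|S_k|/\ln k\to1/2$ uniformly;
\item for all powers of two $n\ge n(\kK)$, the conclusion of Lemma \ref{many} holds with $(\alpha_1,b_1)$ and that of Lemma \ref{few} holds with $(\alpha_2,b_2)$;
\item $\omega\mapsto\|y\|_{X(\omega)}$ is continuous for every $y\in M$.
\end{itemize}
Let $\omega,\omega'\in\kK$ satisfy $Z(\omega)=Z(\omega')$. Primes refer to $\omega'$, and we put
$$d_k=\max\big(\dist(S_k,X'),\ \dist(S'_k,X)\big).$$
The relation $X\sim X'$ bounds $d_k$, but with a constant depending on the pair. We need a bound depending only on $\kK$.

\begin{lem}\label{incl}
Let $n$ be large in terms of $\kK$, and suppose that $d_k\le k^{\alpha_0}$ for all $k\ge n_4$. Then
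$$y_n-y_n'\in V_{n_1}^{\alpha_1,b_1}(\omega')\qquad\text{and}\qquad2V_{n_1}^{\alpha_1,b_1}(\omega')\subset V_{n_2}^{\alpha_2,b_2}(\omega).$$
\end{lem}

\begin{proof}
Choose $N>n$ with $\|y_N-y'_N\|_{X'}<n^{-a}$. Then $y_N-y'_N$ is a sum of terms $\chi(s)\sigma$ with
$$|s|\ge n-1,\qquad\dist(s,X')\le a(1+|s|)^\theta\ln(1+|s|),$$
and there are at most $(1+|s|)^a$ terms at each $s$. To obtain $y_n-y_n'$, subtract the increments of both paths between times $n$ and $N$, written as in \eqref{incr}.

Attach each term $\chi(s)\sigma$ to an even time $k$ which minimizes $|S'_k-s|$. By the first property of $\kK$, we have $k=|s|^{2+o(1)}\ge n_1$ and $|S'_k-s|\le k^{\alpha_1}$. At most $k^{b_1}$ terms are attached to a given $k$. This proves the first assertion.

For the second, a point within $k^{\alpha_1}$ of $S'_k$, with $k\ge n_1$, is within $j^{\alpha_2}$ of some $S_j$ with $j=k^{1+o(1)}\ge n_2$ even. Again the number of terms attached to $j$ is polynomial in $j$.
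\end{proof}

\begin{lem}\label{loc}
We have $d_k\le k^{(1-\delta)/2}$ for all $k$ larger than a constant depending only on $\kK$.
\end{lem}

\begin{proof}
We argue by descending induction on the powers of two. Since $X\sim X'$, the hypothesis of Lemma \ref{incl} holds for all $n$ beyond a threshold depending on the pair. Suppose that it holds for some $n$ which is large in terms of $\kK$. Put $W=W^{b_1}[0,n)(\omega)$ and $V'=V_{n_1}^{\alpha_1,b_1}(\omega')$. Then $y'_n\in W+V'$. By Lemma \ref{many} for $\omega'$, for every multiple $k\le n_4$ of $\ell$,
$$\sz{n^{b_1}B(S'_k,\lambda)\cap(2W+2V')}>n^{1-\epsilon}.$$
But $2W+2V'\subset W^{b_2}[0,n)(\omega)+V_{n_2}^{\alpha_2,b_2}(\omega)$, and $|S'_k|\le n_4^{1/2+o(1)}\le n_3^{\alpha_2}/2$. So Lemma \ref{few} for $\omega$ forces $\dist(S'_k,X)<C_1\lambda$.

We may assume that \eqref{diam} also holds on $\kK$ for $n\ge n(\kK)$. Exchanging the two paths, we obtain
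$$d_k\le(C_1+1)\lambda\le k^{(1-\delta)/2}\qquad\text{for }n_5\le k\le n_4,$$
because $(1-5\delta)(1-\delta)>1-6\delta$. As $(1-\delta)/2<\alpha_0$, the hypothesis of Lemma \ref{incl} holds for $n/2$. The induction therefore continues down to a value of $n$ depending only on $\kK$. The intervals $[n_5,n_4]$ cover all large integers, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop1}:} Since $\theta>1-\delta$, Lemma \ref{loc} shows that $X\sim X'$ with a constant depending only on $\kK$. Hence $w_X\le C_\kK w_{X'}$. Summing \eqref{incr} over $k\ge n$ for both paths, we find a sequence $e_n\to0$ depending only on $\kK$ such that, for all $k$ and $n$,
\begin{equation}\label{closed}
d_k\le C_\kK+k^{(1-\delta)/2},\qquad\|y_n-y'_n\|_X\le e_n .
\end{equation}
Conversely, \eqref{closed} implies $Z(\omega)=Z(\omega')$. Each inequality in \eqref{closed} is a closed condition on $\kK\times\kK$. Indeed $S_k$ and $y_n$ are locally constant, $\dist(s,X(\omega))$ is continuous by the first property of $\kK$, and $\|y\|_{X(\omega)}$ is continuous by the third.\hfill$\square$

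\section{Proof of Propositions \ref{prop2} and \ref{prop3}}\label{secp2}

\noindent\textbf{Proof of Proposition \ref{prop2}:} Let $n$ be a large power of $2$. Let $\omega,\omega'\in\kK$ have the same image under $Z$ and the same skeleton. Lemmas \ref{loc} and \ref{incl} give $y_n-y_n'\in V_{n_2}^{\alpha_2,b_2}(\omega)$. The two paths have the same thin tubes, so
$$y_{n_3}-y'_{n_3}\in W^{b_2}[0,n_3)\cap\big(W^{b_2}[n_3,n)+V_{n_2}^{\alpha_2,b_2}(\omega)\big).$$
By Lemma \ref{few} with $E=\{0\}$, this set has at most $\exp(n^{1-\epsilon})$ elements. The linear part $T_{n_3}$ takes polynomially many values, because it lies in a ball of a finitely generated abelian group. Summing over the skeletons gives
$$\ln N_j(n_3)\le Cn^{1-\epsilon}\ln n=o(n_3).\eqno\square$$

\medskip\noindent\textbf{Proof of Proposition \ref{prop3}:} Let $\omega$ and $\omega'$ be independent, and $0<\eta<1/2-\alpha_0$. With probability tending to $1$, the points $S_k$ with $k\ge n^{1+\eta}$ are at distance more than $\sqrt n$ from $S'_n$, and the others are covered by $n^{1+\eta-2\alpha_0+o(1)}$ balls of radius $n^{\alpha_0}$. Since $\pp(S'_n=s)\le Cn^{-r/2}$ and $r\ge3$, it follows that $\pp(\dist(S'_n,X)\le n^{\alpha_0})\to0$. Hence $X\not\sim X'$ almost surely.\hfill$\square$

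\section{The remaining cases}\label{secrest}

\noindent\textbf{Proof of Theorem \ref{main}(a):} Let $\kK$ be the set of paths with $|S_k-k\phi|\le C+k^{2/3}$ for all $k$. Its probability is close to $1$ when $C$ is large. The function
$$c_v=\|l_v\|+\max_{\sigma\in\Sigma}\ln^+|\sigma|_v+\mathbf 1_{\{v\text{ archimedean}\}}$$
is integrable, and on $\kK$, by \eqref{incr},
\begin{equation}\label{drift}
\ln|y_{k+1}-y_k|_v\le k\phi_v+Cc_v(1+k^{2/3}).
\end{equation}
So $y_n$ converges at every $v$ with $\phi_v<0$. By dominated convergence it converges in the Polish space $\mathbf B^-$, on which $\Gamma$ acts by homeomorphisms.

We have $\int\phi_v\,dv=0$ and $\int|\phi_v|\,dv>0$. Given $\eta>0$, choose $\zeta>0$ such that the set $\kV_\zeta=\{\phi_v<-\zeta c_v\}$ satisfies
$$(1+\eta)\int_{\kV_\zeta}|\phi_v|\,dv>\int\phi_v^+\,dv.$$
Consider two paths of $\kK$ with the same limit, the same $T_n$, and the same increments between times $n$ and $n'=\lceil(1+\eta)n\rceil$. Let $y$ be a coordinate of $y_n-y'_n=y_{n'}-y'_{n'}$. Summing \eqref{drift} over $k<n$ gives $\ln|y|_v\le n\phi_v^++Cc_vn^{2/3}$ for all $v$. Summing it over $k\ge n'$ gives $\ln|y|_v\le n'\phi_v+Cc_vn^{2/3}$ for almost all $v\in\kV_\zeta$. For large $n$ these bounds contradict $\int\ln|y|_v\,dv=0$, unless $y=0$.

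So $x_n$ takes at most $n^C(\Card\supp\mu)^{\eta n}$ values on each fibre in $\kK$. We conclude by \eqref{count} and Theorem \ref{crit}.\hfill$\square$

\medskip\noindent\textbf{Proof of Theorem \ref{main}(b):} This part is essentially contained in \cite{EF}, and we recall the argument. Random walks on virtually nilpotent groups have a trivial boundary (see \cite{KV}), which settles the abelian case. If $r\le2$, the kernel of $s$ is virtually nilpotent and recurrent, and passing to a recurrent subgroup does not change the boundary \cite{F1}.

If $r\ge3$ and $\kappa\le2$, we are not in the free case. For $\eta>0$, the event $\max_{k\le n}|S_k|\le\eta\sqrt n$ has probability bounded below as $n\to\infty$. By Lemma \ref{box}(i), on this event $x_n$ takes at most $\exp(C\eta^2n)$ values. By the Shannon theorem for random walks \cite{Der,KV}, the asymptotic entropy is at most $C\eta^2$. It is therefore zero, and the boundary is trivial.\hfill$\square$

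\medskip\noindent\textbf{Proof of Corollary \ref{cor}:} The element $x_n$ is determined by its primary components $x_n^i$. Let $\bnd_i$ be their boundary maps. Then
$$H\big(x_n\,|\,(\bnd_i)_i\big)\le\sum_iH(x_n^i\,|\,\bnd_i)=o(n),$$
and Theorem \ref{crit} applies.

Now let $\Gamma$ be a finitely generated metabelian group whose commutator subgroup $\Gamma'$ is torsion-free. Let $G=\Gamma/\Gamma'$, let $\mathfrak a$ be the augmentation ideal of $\Z\Gamma$, and let $N=\Z G\otimes_{\Z\Gamma}\mathfrak a$. Crowell's exact sequence $0\to\Gamma'\to N\to\Z G$ \cite{Cro} shows that $N$ is a torsion-free abelian group, and that $\gamma\mapsto(1\otimes(\gamma-1),\gamma\Gamma')$ embeds $\Gamma$ in $N\rtimes G$.

By primary decomposition, the finitely generated $\Q G$-module $N\otimes\Q$ embeds in a finite sum of modules of finite length over local rings of $\Q G$. By Cohen's theorem, each of them is a finite dimensional vector space over a coefficient field, on which $G$ acts linearly. Embedding these fields in $\C$ and extending scalars makes $\Gamma$ a group of affine maps of some $\C^d$ with commuting linear parts.\hfill$\square$

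\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{profile}:} Embed $M$ in a free $A$-module of finite rank. It is enough to construct the $p_j$ for each coordinate and to add them. So we assume $U_j\subset A$. Put $G_i=q^{2i}D_{2i\rho}$. For large $C_0$, the coordinates of $qB(s,\rho)$ lie in $\chi(s)G_1$. In (ii) we are thus given
$$0\ne u=u_0+\dots+u_J\in\chi(s)G_1,\qquad u_j\in U_j.$$

In the free case take $\Delta=\Z^r$. Let $E_j$ be the set of lexicographically leading exponents of the non-zero elements of the $\Q$-span of $U_j^*\cup\dots\cup U_J^*$, and $E_{J+1}=\emptyset$. Then $\Card(E_j\setminus E_{j+1})$ is at most the dimension $e$ of the span of $U_j^*$. From $\min(e,q_j)\ln3\le\sz{q_jU_j^*}\le q_j$ we get $e\le\sz{q_jU_j^*}$. Let $\rho^rp_j(s)$ be the number of points of $E_j\setminus E_{j+1}$ within $3\rho$ of $s$. Then (i) holds, and (ii) follows by considering the leading exponents of the $\chi(t)u$ with $|t|\le\rho$.

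From now on we are not in the free case.

\smallskip\noindent\textit{First step: a noise of positive entropy.} Choose $\tau$ coordinate vectors whose images under $\chi$ are algebraically independent, and one more in characteristic $0$. They span $\Delta\cong\Z^\kappa$. The kernel of $\Z[\Delta]\to A$ is a prime of height one, so it is generated by one element $f$.

The Mahler measure $\mathsf M=\mathsf M(f)$ is larger than $1$. In characteristic $p$ this holds because $f=p$. In characteristic $0$, an integer Laurent polynomial of Mahler measure $1$ is, up to a unit, a product of cyclotomic polynomials in monomials \cite{Boy}. This is excluded because $\chi$ is injective.

Let $\varepsilon_t$, $t\in\Delta$, be independent integers with law proportional to $e^{-k^2}$ on $|k|\le k_0$. For large $k_0$,
$$h:=\ln\sum_{|k|\le k_0}e^{-k^2}-\ln\sum_{k\in\Z}e^{-\mathsf M^2k^2}>0.$$
We claim that for every cube $E\subset\Delta$,
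\begin{equation}\label{pos}
H\Big(\sum_{t\in E}\varepsilon_t\chi(t)\Big)\ge h\Card E .
\end{equation}
The relations supported in $E$ form a lattice in $\Z^E$, with a basis made of at most $\Card E$ monomial multiples of $f$. Order them lexicographically. If $g$ is a real Laurent polynomial with leading coefficient $1$, then $\|fg\|_2\ge\mathsf M(f)\mathsf M(g)\ge\mathsf M$. So all the Gram--Schmidt vectors of this basis have length at least $\mathsf M$. The function $x\mapsto\sum_ke^{-\mathsf M^2(k+x)^2}$ is largest at $0$, by Poisson summation. Summing over one basis coefficient at a time, we see that the sum of $e^{-\|z\|_2^2}$ over any coset of the lattice is at most $(\sum_ke^{-\mathsf M^2k^2})^{\Card E}$. Hence every value of the sum in \eqref{pos} has probability at most $e^{-h\Card E}$, which proves the claim.

\smallskip\noindent\textit{Second step: the entropy of a cell.} Let $R=\lfloor i_0\rho\rfloor$, where $i_0$ is a large integer constant. For $s\in\Z^r$ let $N_s$ be $\chi(s)$ times a copy of the sum in \eqref{pos} over $E=\{0,\dots,R-1\}^\kappa$, all copies being independent. For a finite set $E$ write $N_E=\sum_{s\in E}N_s$. Order $R\Delta$ lexicographically. For $Y$ independent of the $N_s$ and with finitely many values, put
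$$c_s(Y)=\inf_E\big[H(Y+N_E+N_s)-H(Y+N_E)\big],$$
where $E$ runs over the finite sets of points of $s+R\Delta$ which precede $s$. By \eqref{submod}, the bracket decreases when $E$ grows or when an independent variable is added to $Y$. The chain rule on large cubes and \eqref{pos} give $c_s(0)\ge hR^\kappa$.

For independent $Y$ and $Y'$ we have
\begin{equation}\label{mass}
\sum_{t\in s+R\Delta}\big(c_t(Y)-c_t(Y+Y')\big)\le H(Y').
\end{equation}
Indeed, take a finite set $E\subset s+R\Delta$, and for $t\in E$ replace $c_t$ by the bracket for the predecessors of $t$ in $E$. The terms are non-negative, and their sum telescopes to
$$\big[H(Y+Y')-H(Y)\big]-\big[H(Y+Y'+N_E)-H(Y+N_E)\big]\le H(Y').$$
Let $E$ grow and use Fatou's lemma.

\smallskip\noindent\textit{Third step: the functions $p_j$.} By hypothesis there is a least integer $0\le m_j<q_j$ with $\sz{(m_j+1)U_j^*}-\sz{m_jU_j^*}\le2^{-j}$. Let the $Y_j$ be independent and uniform on $m_jU_j^*$, and set
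$$p_j(s)=\frac{2}{hR^\kappa}\Big(c_s\big(\textstyle\sum_{i>j}Y_i\big)-c_s\big(\sum_{i\ge j}Y_i\big)\Big).$$
These functions have the required dependence and equivariance. Since $R\Delta$ has index $R^\kappa$ in $\Delta$, \eqref{mass} gives (i).

It remains to prove (ii). By Lemma \ref{box}(i), $\sz{G_{3i_0}}\le CR^\kappa$ with $C$ independent of $i_0$. So if $i_0$ is large, there is $i\in[i_0,3i_0]$ with
$$\sz{G_{i+2}}-\sz{G_i}\le CR^\kappa/i_0\le hR^\kappa/4.$$
For large $i_0$ we also have $N_0\in G_i$, because $q\ge\rho$, and $hR^\kappa\ge8$. We take $C_0\ge6i_0$.

Let $\Theta$ be uniform on $G_i$ and independent of everything else, and let $Y=\sum_jY_j$. As $A$ is a domain, $H(u\Theta)=\sz{G_i}$, while $u\Theta+N_s\in\chi(s)G_{i+2}$. Also $u_j\Theta\in U_j^*$, so
$$H(Y+u\Theta)-H(Y)=I(\Theta;Y+u\Theta)\le\sum_j\big[H(Y_j+u_j\Theta)-H(Y_j)\big]\le2 .$$
Using \eqref{submod} once more,
\begin{align*}
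c_s(Y)&\le H(Y+N_s)-H(Y)\le H(Y+u\Theta+N_s)-H(Y+u\Theta)+2\\
&\le H(u\Theta+N_s)-H(u\Theta)+2\le hR^\kappa/2 .
\end{align*}
Since $c_s(0)\ge hR^\kappa$, we obtain $\sum_jp_j(s)\ge1$.\hfill$\square$

\end{document}
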